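# Strong approximation for $\mathbb A^1$-connected varieties over complex function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth $\mathbb A^1$-connected variety over the function field of a complex curve satisfies strong approximation off any one place. This answers a question of Chen and Zhu. We also characterize $\mathbb A^1$-connectedness in every dimension by the positivity of the logarithmic tangent bundle. The proofs use rational points of the evaluation space of Abramovich, Chen, Gillam and Marcus.

## 1. Introduction

Varieties are quasi-projective, geometrically integral and of characteristic zero. A smooth variety $U$ is **$\mathbb A^1$-connected**, or log rationally connected, if over the algebraic closure there is a family $\sigma:M\times\mathbb A^1\to U$ with $(\sigma_0,\sigma_1):M\to U\times U$ dominant. For projective $U$ this is rational connectedness.

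Let $B$ be a smooth projective complex curve and $K=\mathbb C(B)$. A $K$-variety $U$ satisfies *strong approximation off* a finite set $S\subset B$ if $U(K)$ is dense in the restricted product $\prod'_{b\notin S}U(K_b)$. Chen and Zhu asked whether this holds for $\mathbb A^1$-connected varieties [CZ1, Question 1.3].

**Theorem A.** *Every smooth $\mathbb A^1$-connected $K$-variety satisfies strong approximation off every nonempty finite set of places.*

Geometrically, every smooth surjective morphism onto a smooth affine complex curve, with $\mathbb A^1$-connected general fibre, has an algebraic section. Finitely many jets of the section may be prescribed, also in bad fibres. This is a logarithmic Graber–Harris–Starr theorem. For constant families over $\mathbb A^1$, the hypothesis is clearly necessary for strong approximation.

**Theorem B.** *Let $X$ be a smooth complex projective variety, $D$ a reduced simple normal crossings (snc) divisor, and $U=X\setminus D$. The following are equivalent.*

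1. *$U$ is $\mathbb A^1$-connected.*
2. *There is a map $f:C\to X$ from a smooth projective curve of some genus $g$, meeting $U$, with $\mu_{\min}(f^*T_X(-\log D))\ge 2g+1$.*
3. *No $\Omega^p_X(\log D)$ with $p>0$ has a pseudoeffective invertible subsheaf.*

*Suppose that $\dim X\le3$, or more generally that nonvanishing holds for log canonical pairs of dimension at most $\dim X$. Then these are also equivalent to:*

4. *$H^0(X,\Omega^1_X(\log D)^{\otimes m})=0$ for all $m>0$.*

Nonvanishing is the statement that a pseudoeffective $K+\Delta$ is $\mathbb Q$-effective. It reduces to smooth varieties without boundary [Ha], where a proof has been announced [O]. We do not use that announcement.

**Theorem C.** *Let $X$ be a smooth projective $K$-variety of dimension at least two, and $D$ a smooth, ample, rationally connected divisor. Then $X\setminus D$ satisfies strong approximation off any place.*

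For example, this covers affine complete intersections in $\mathbb A^n$ of dimension at least two and degrees $d_i$ with $\sum d_i\le n-1$, provided the projective closure and its section at infinity are smooth complete intersections. The bound is sharp, since $K_X+D$ is effective when $\sum d_i\ge n$.

Theorems A and B use one result from a recent preprint, Z. Xu's theorem (F6) below. Theorem C and Theorem 4.1 do not.

### Previous results

For projective varieties, sections exist by [GHS], and weak approximation at good places is due to Hassett and Tschinkel [HT1]. Du, Guo and Xie recently proved algebraic Runge approximation for smooth projective rationally connected fibrations [DGX]. Weak approximation at all places has been announced by Starr and Tian (see [CaT]). These results do not keep a section away from a divisor.

For open varieties, Zariski density of integral points was known for certain pairs with smooth boundary [HT2, CZ1]. Strong approximation was known for homogeneous spaces of semisimple groups [Co], and under an "$\mathbb A^1$-simple connectedness" hypothesis [CZ2]; see also [Bo]. For complete intersections, that method needs a bound quadratic in the degrees. The complex varieties of the type in Theorem C are known to be Oka [ADGWX], which is a statement about holomorphic maps.

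Theorem B was known for $D=0$ [CDP] and for surfaces [KM, Z]. A sufficient condition on the boundary strata is given in [CZ3]. In higher dimension, logarithmic bend-and-break [CT1] gives covering families of affine lines, and [X, CT2] treat klt log Fano pairs. Finding connecting families from positivity alone is a problem of Campana [Ca], which Theorem B solves for reduced boundaries. For log canonical Fano pairs, (2)$\Rightarrow$(1) was predicted in [JLR1, §1.3].

### Method

The idea of [ACGM] is to record the contact of a curve with the boundary as a standard log point. These points have a moduli space $\wedge X=\coprod_c\wedge_cX$, built from fibre products over $[\mathbb A^1/\mathbb G_m]$. There it serves to define Gromov–Witten invariants. We use its rational points.

Conjugate affine lines can be glued along a rational log point, giving a very free affine line over $K_v$ (§3). One such line suffices to construct sections whose only pole is at $v$ (§4). The rational log point comes from a rationally connected family of endpoints, constructed in §§5–6.

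## 2. Quoted results

"Rationally connected" always includes geometrically integral. A *standard boundary* is a divisor $\Delta=\sum_G(1-1/m_G)G$ with $m_G\in\{1,2,\dots,\infty\}$. If all $m_G$ are finite, the *orbifold of $(V,\Delta)$* is the stack of $m_G$-th roots along the divisors $G$, over the open set where $V$ and $\operatorname{Supp}\Delta$ are smooth.

**(F1)** A rationally connected projective $K$-variety has Zariski dense $K$-points. A fibration with rationally connected base and general fibre has rationally connected total space [GHS], [Ko1, IV.6].

**(F2)** Let $\mathcal O$ be the local ring of a prime divisor on a normal variety. If an integral projective $\mathcal O$-scheme has rationally connected generic fibre, then its closed fibre contains a rationally connected subvariety defined over the residue field [HX].

**(F3)** Let $\mathcal U_1$ be a model of a smooth $K$-variety over an open set $C\subset B$, with a formal section at every point of $C$. Fix nonempty open sets of formal sections at finitely many points. Then there is a model $\mathcal U\to\mathcal U_1$, smooth and surjective over $C$, whose formal sections at those points lie in the given sets. This is Néron smoothening [BLR, Ch. 3].

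Thus strong approximation off $B\setminus C$ means that every smooth surjective model over $C$ has a section.

**(F4)** Consider a holomorphic submersion onto an open Riemann surface $W$. Let $Q\subset W$ be a finite union of disjoint closed discs and disjoint smooth arcs attached transversally at their endpoints. A smooth section over $Q$, holomorphic near the discs, is a uniform limit of sections holomorphic near $Q$ (Mergelyan approximation). A holomorphic section over $W$ has a neighbourhood fibrewise biholomorphic to a neighbourhood of the zero section of $W\times\mathbb C^n$. See [F, §§3.3, 3.8].

**(F5)** If a projective $\mathbb Q$-factorial dlt pair has $K+\Delta$ not pseudoeffective, an MMP with ample scaling ends in a Mori fibre space. This is [BCHM, Corollary 1.3.3], applied to a klt boundary equivalent to $\Delta$ plus a small ample divisor. By spreading out, it applies over fields finitely generated over $\mathbb C$.

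**(F6)** Let $(V,\Delta)$ be a complex projective klt pair of positive dimension, with standard boundary and $-(K_V+\Delta)$ nef and big. Then its orbifold $\mathcal V$ receives a *free* map $f:\mathbb P^1\to\mathcal V$, that is, a nonconstant map with $f^*T_{\mathcal V}$ globally generated [X, Theorem 3.1].

We also use that a morphism of complex varieties is a topological fibre bundle over a dense Zariski open set of its target [V].

## 3. The evaluation space

Let $U$ be smooth over a field $k$. Choose a projective snc compactification $(X,D)$, with $D=D_1+\dots+D_s$ and each $D_i$ smooth. Put $T^{\log}=T_X(-\log D)$ and $\mathcal A=[\mathbb A^1/\mathbb G_m]$. The $D_i$ define a smooth morphism $X\to\mathcal A^s$ with relative tangent bundle $T^{\log}$.

Write $\mathbb P^1=\mathbb A^1\cup\{\infty\}$, with coordinate $w$. For $c\in\mathbb N^s$, the divisors $c_i[\infty]$ define a map $\mathbb P^1\to\mathcal A^s$. Set
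$$X_c=X\times_{\mathcal A^s}\mathbb P^1 .$$
This is a quasi-projective scheme, smooth over $\mathbb P^1$. Over $\mathbb A^1$ it equals $U\times\mathbb A^1$. Near $\infty$ it is given by $x_i=\lambda_iw^{-c_i}$, where $x_i$ is a local equation of $D_i$ and $\lambda_i$ is an invertible variable.

The fibre $E_c$ over $\infty$ is therefore a split torus bundle over an open stratum of $(X,D)$. It parametrizes maps from the standard log point to $X$ with contact order $c$. The quotient $[E_c/\mathbb G_m]$ is the open part of the evaluation space $\wedge_cX$ where the minimal log structure is trivial.

An *$\mathbb A^1$-curve* is a morphism $\gamma:\mathbb A^1\to U$, which we extend to $\mathbb P^1\to X$. Those of contact order $c$ are exactly the sections of $X_c\to\mathbb P^1$. They form a $k$-scheme $H_c$, with a logarithmic evaluation map $\operatorname{ev}_\infty:H_c\to E_c$.

Call $\gamma$ **very free** if $\gamma^*T^{\log}$ is ample. Call a curve over an extension of $k$ **generic** if $(\gamma(0),\gamma(1))$ lies over the generic point of $U\times_kU$.

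**Lemma 3.1.** *At a very free curve, the maps $(\operatorname{ev}_0,\operatorname{ev}_1):H_c\to U\times U$ and $\operatorname{ev}_\infty:H_c\to E_c$ are smooth. A generic curve is very free on every snc compactification.*

*Proof.* The section $\gamma$ has normal bundle $\gamma^*T^{\log}$. The first assertion follows from $H^1(\gamma^*T^{\log}(-2))=0$. If $\gamma$ is generic, its closure in $H_c$ dominates $U\times U$. By generic smoothness, $H^0(\gamma^*T^{\log})$ surjects onto the sum of the fibres at $0$ and $1$. So every summand has positive degree. ∎

Hence $\mathbb A^1$-connectedness is equivalent to the existence of a very free curve, and to the existence of a generic curve.

The next lemma adapts Kollár's gluing of conjugate curves [Ko2]. The case of a smooth boundary is studied in [CZ1].

**Lemma 3.2.** *Suppose that a very free curve $\gamma$ over $\bar k$ has $\gamma(\infty)\in X(k)$. Then there is a very free curve over every complete discretely valued field $F\supset k$.*

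*Proof.* The fibre of $E_c$ over $\gamma(\infty)$ has dense $k$-points, and $\operatorname{ev}_\infty$ is open on very free curves. So we may assume that $\epsilon=\operatorname{ev}_\infty(\gamma)$ lies in $E_c(k)$. Let $\gamma$ be defined over the field $k'=k[w]/(P)$.

Let $\mathcal C$ be the blow-up of $\mathbb P^1\times\mathbb A^1_t$ at the closed point $P(w)=t=0$. Its fibre over $t=0$ is $C_0\cup C_1$, with $C_0=\mathbb P^1_k$ and $C_1=\mathbb P^1_{k'}$. The function $\zeta=P(w)/t$ defines a morphism $\mathcal C\to\mathbb P^1$. It contracts $C_0$ to $\infty$ and is a coordinate on $C_1$.

So $\epsilon$ and $\gamma$ glue to a section of the smooth morphism $\zeta^*X_c\to\mathcal C$ over $C_0\cup C_1$. Geometrically this curve is a comb. The normal bundle $N$ of the section is trivial on the handle and ample on the teeth. Thus $H^1(N)=H^1(N(-p-q))=0$ for general points $p,q$ of one tooth.

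The scheme of sections over the fibres of $\mathcal C\to\mathbb A^1_t$ is therefore smooth over $\mathbb A^1_t$ at this $k$-point. Its $F$-points are Zariski dense near that point. A general one has $t\ne0$, and has ample normal bundle by semicontinuity. For $t\neq0$ the only pole of $\zeta$ is $w=\infty$, so this section is a very free $\mathbb A^1$-curve. ∎

**Lemma 3.3.** *A complex $\mathbb A^1$-connected variety has finite fundamental group. Its connected finite étale covers are $\mathbb A^1$-connected.*

*Proof.* The curves through a general point give a dominant map $N\times\mathbb A^1\to U$, with $N$ smooth and connected, which is constant on $N\times\{0\}$. This map is null-homotopic. But the image of $\pi_1$ under a dominant map of smooth varieties has finite index. For the second assertion, a generic curve lifts to a generic curve on the cover. ∎

## 4. Sections with one pole

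Call a $K$-variety *simply connected* if the general fibres of a model are.

**Theorem 4.1.** *Let $U$ be a smooth simply connected $K$-variety with snc compactification $X$. Let $v\in B$, and let $\gamma$ be a very free curve over $K_v$. Then every smooth surjective model $\mathcal U\to B\setminus\{v\}$ has a section. The section can be chosen in any given neighbourhood of $\gamma(\infty)$ in $X(K_v)$.*

The proof divides $B$ into two regions, each carrying a holomorphic section. Along their common border we join the sections by a family of $\mathbb A^1$-curves. We then move along these curves by a function whose only pole is $v$.

*Proof.* Let $M$ be the component of the very free locus containing $\gamma$, with universal map $\sigma:M\times\mathbb P^1\to X$. Until Step 5, assume that $x=\gamma(1)$ lies in $U(K)$.

**Step 1: models.** Put $N=\sigma_1^{-1}(x)$. The map $\sigma_0:N\to U$ is smooth. Spread $M,N,\sigma,x$ out over a dense Zariski open set $B^\circ\subset B\setminus\{v\}$. Choose a dense Zariski open set $\mathcal U^\circ\subset\mathcal U|_{B^\circ}$ over which $\mathcal N\to\mathcal U$ is a topological fibre bundle. The connected components of its fibres form a finite covering $\Pi\to\mathcal U^\circ$.

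Shrink $B^\circ$ so that $\mathcal U^\circ\to B^\circ$ is a fibre bundle, whose fibres $U_b^\circ$ are dense in the simply connected varieties $U_b$. Perturb $\gamma$ in $N(K_v)$ so that it is given by convergent Laurent series and $\gamma(0)$ lies in the generic fibre of $\mathcal U^\circ$.

We now add charts over $v$. Let $z$ be a parameter at $v$. Let $a$ be a convergent $K_v$-point of a smooth $K$-scheme, with étale coordinates $y$. For $e\gg0$, Hensel's form of the implicit function theorem solves
$$y=y(a)+z^ep$$
by a point $a(z,p)$ with $a(z,0)=a$. This point is holomorphic in $(z,p)$ near the origin, apart from a possible pole along $z=0$. Glue this $(z,p)$-chart to the model. Its holomorphic sections are $K_v$-points, as close to $a$ as we wish when $e$ is large.

Apply this to $\gamma(0)$, $x$ and $\gamma$ with the same $e$. On $M$ use coordinates extending the pullbacks of the other two systems. We obtain complex manifolds $\mathcal U_0,\mathcal U_1$ over $B$, both equal to $\mathcal U$ away from $v$, and $\mathcal M$ over $B^\circ\cup\{v\}$. The map
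$$(\sigma_0,\sigma_1):\mathcal M\to\mathcal U_0\times_B\mathcal U_1$$
is a submersion. In the new charts it is a coordinate projection. Extend $\mathcal N$ as $\sigma_1^{-1}(x)$.

**Step 2: a section with trivial boundary monodromy.** Take small disjoint closed discs $\mathbb D_b$ around the points of $B\setminus B^\circ$. On $\mathbb D_v$ put $f=\gamma(0)$. On each other disc choose a holomorphic section $f$ of $\mathcal U$ with $f(\partial\mathbb D_b)\subset\mathcal U^\circ$. This is possible because $\mathcal U$ is smooth and surjective.

Attach arcs to the discs so that the union $Q$ is connected and $B\setminus Q$ is an open disc. Extend $f$ over the arcs as a section of $\mathcal U^\circ$. Let $\partial$ be the boundary loop of $Q$, based at a point $o\in\partial\mathbb D_v$. It is null-homotopic in $B^\circ$, so the class of $f(\partial)$ comes from $\pi_1(U_o^\circ)$.

Since $U_o$ is simply connected, $\pi_1(U_o^\circ)$ is generated by meridians. These are boundaries of small holomorphic discs in $U_o$, joined to the base point by paths in $U_o^\circ$. Their monodromies on $\Pi$ generate a finite group, and so generate it as a monoid. Hence the product of $f(\partial)$ with suitable meridians has trivial monodromy.

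We can multiply $f(\partial)$ by any meridian by enlarging $Q$. Let the meridian come from a disc $\delta(\xi)$, $|\xi|\le1$. In local product coordinates on $\mathcal U$, put
$$f(z)=\delta((z-z_0)/\varepsilon)\qquad(|z-z_0|\le\varepsilon),$$
where $z_0\notin Q$ is close to $o$ and $\varepsilon$ is small. The boundary of this section is homotopic in $\mathcal U^\circ$ to that of $\delta$. Join the new disc to $Q$ by a short arc, over which $f$ follows the path belonging to the meridian. The complement of $Q$ is still a disc.

We may thus assume that $f(\partial)$ has trivial monodromy on $\Pi$. By (F4), approximate $f$ by a holomorphic section $f_0$ of $\mathcal U_0$ near $Q$. Then $f_0(\partial)$ also has trivial monodromy. Put $f_1=x$.

**Step 3: joining the two sections.** Choose an arc $\lambda$ with two nearby endpoints on $\partial\mathbb D_v$, which runs once around $B\setminus Q$ close to its boundary. Put $\Gamma=\mathbb D_v\cup\lambda$. Then
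$$B\setminus\Gamma=B_0\sqcup B_1,$$
where $B_1\subset B\setminus Q$ is a disc, and $f_i$ is holomorphic near $\overline{B_i}\cup\Gamma$.

Near $\mathbb D_v$, the charts of Step 1 give a holomorphic lift $g$ of $f_0$ to $\mathcal N$. The loop $f_0(\partial B_1)$ lies in $\mathcal U^\circ$ and has trivial monodromy on the components of the fibres of $\mathcal N$. So $g$ extends along $\lambda$ as a lift of $f_0$.

Apply (F4) to the submersion $f_0^*\mathcal N$. We get a holomorphic section $g$ of $\mathcal M$ on a neighbourhood $A$ of $\Gamma$, with $\sigma_0g=f_0$ and $\sigma_1g=f_1$.

**Step 4: gluing.** By (F4), choose fibre coordinates in $\mathbb C^n$ near each $f_i$, in which $f_i=0$. After shrinking $A$, the submersion $(\sigma_0,\sigma_1)$ has a holomorphic right inverse $\Phi(z,p,q)$ for $z\in A$ and small $p,q\in\mathbb C^n$, with $\Phi(z,0,0)=g(z)$. To construct it, take fibre coordinates near $g$ and restrict to a holomorphic complement of the kernel of the differential. Such a complement exists because $A$ is Stein.

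Choose a regular neighbourhood $A'\Subset A$ of $\Gamma$. Write the complement of a thinner closed regular neighbourhood as $V_0\sqcup V_1$, with $V_i\Subset B_i$. Put $O_i=V_i\cap A'$. Write $H^\infty$ for bounded holomorphic functions. For small
$$\alpha_i\in H^\infty(V_i)^n,\qquad p,q\in H^\infty(A')^n,\qquad \rho_i\in H^\infty(O_i),$$
consider the equations
$$\sigma\big(\Phi(z,p(z),q(z)),\,i+\rho_i(z)\big)-\alpha_i(z)=0\qquad(z\in O_i,\ i=0,1).\tag{$*$}$$
The left side is a holomorphic map of Banach spaces. For $\rho_0=\rho_1=0$ it is the linear map $(p-\alpha_0,\ q-\alpha_1)$.

This linear map has a bounded right inverse. Indeed, fix a cutoff function $\chi$ equal to $0$ near $V_0\setminus A'$ and to $1$ near $A'\setminus V_0$. Given $h\in H^\infty(O_0)^n$, solve $\bar\partial\beta=h\bar\partial\chi$ on $V_0\cup A'$. This set is relatively compact in an open Riemann surface, so a Cauchy kernel gives a solution operator bounded in the sup norm. Then $p=(1-\chi)h+\beta$ and $\alpha_0=\beta-\chi h$ are holomorphic, and $p-\alpha_0=h$. The same argument applies on $O_1$.

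By the implicit function theorem, $(*)$ has a small solution for all sufficiently small $\rho_0,\rho_1$.

The complement of $\overline{V_0}\cup\overline{V_1}$ is connected and contains $v$. By Runge's theorem, there is a regular function $r$ on $B\setminus\{v\}$ arbitrarily close to $0$ on $\overline{V_0}$ and to $1$ on $\overline{V_1}$. Adding a small multiple of another regular function, we make its pole order at $v$ as large as we wish.

Solve $(*)$ with $\rho_i=r-i$, and put $g'=\Phi(z,p,q)$. Then $\alpha_0$, $\sigma(g',r)$ and $\alpha_1$ glue to a holomorphic section of $\mathcal U$ over $B\setminus\{v\}$. The middle piece lies in $\mathcal U$ because $r$ is finite away from $v$.

This section is meromorphic at $v$, hence algebraic. If $e$ and the pole order of $r$ are large, then $(g',r)$ is $v$-adically close to $(\gamma,\infty)$. So the section is close to $\gamma(\infty)$.

**Step 5: removing the assumption on $\gamma(1)$.** By (F1), some $x_0\in U(K)$ has $\sigma_1^{-1}(x_0)\neq\emptyset$. This fibre has $K_{v'}$-points for almost all $v'$. Apply the case already proved at such a place $v'\ne v$. By (F3), $U(K)$ is dense in $U(K_v)$. Since $\sigma_1$ is smooth, we can perturb $\gamma$ so that $\gamma(1)\in U(K)$. ∎

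**Lemma 4.2.** *Let $\mathcal U\to B\setminus\{v\}$ be a smooth surjective model of an $\mathbb A^1$-connected $K$-variety $U$. Then some simply connected finite étale cover $U'\to U$ over $K$ has a smooth surjective model over $B\setminus\{v\}$ mapping to $\mathcal U$.*

*Proof.* Remove a finite set $\Sigma$ so that $\mathcal U$ is a fibre bundle over $B^\circ=B\setminus(\Sigma\cup\{v\})$. By Lemma 3.3, the exact sequence
$$1\to\pi_1(U_o)\to\pi_1(\mathcal U|_{B^\circ})\to\pi_1(B^\circ)\to1$$
has finite kernel. Since $v$ has been removed, $\pi_1(B^\circ)$ has a free basis containing a loop around each $b\in\Sigma$. Lift these loops using local sections of $\mathcal U$ at the points $b$, and extend to a splitting.

The image of the splitting defines a finite cover, which is algebraic by the Riemann existence theorem. Its fibres are the universal covers of the $U_b$. The chosen local sections lift over punctured discs. They therefore lift over full discs to the normalization of $\mathcal U$ in the cover. Now apply (F3). ∎

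**Corollary 4.3.** *Let $K=\mathbb C(w)$, and let $\mathcal U\to\mathbb A^1$ be a smooth surjective model of $U\subset X$. Let $h:X\to Y_K$ be a morphism, with $Y$ projective over $\mathbb C$. Let $\gamma$ be a very free curve over $\overline{K_\infty}$, and let $y\in Y(\mathbb C)$ be the specialization of $h(\gamma(\infty))$. Then for some $\ell\geq 1$ there is a map $s:\mathbb A^1\to\mathcal U$ over $w\mapsto w^\ell$ with $(hs)(\infty)=y$.*

*Proof.* The field $K_\infty$ has infinite transcendence degree over $K$. By Lemma 3.1 we can therefore perturb $\gamma$ to a generic curve without changing $y$. It lifts to the cover of Lemma 4.2 over some field $\mathbb C((w^{-1/\ell}))$. The lift is generic, hence very free on an snc compactification mapping to $X$. Apply Theorem 4.1 after the base change $w\mapsto w^\ell$. ∎

## 5. Curves on log Fano orbifolds

We use the usual deformation theory of maps from curves to smooth Deligne–Mumford stacks. In particular, a general deformation of a free curve avoids any given closed set of codimension two.

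The next statement follows from (F6) by known arguments; compare [JLR2, §5] and [CT2]. We include a proof of the form we need.

**Proposition 5.1.** *In the situation of (F6), there is a map $f:\mathbb P^1\to\mathcal V$ with $f^*T_{\mathcal V}$ ample.*

*Proof.* After a small modification we may assume that $V$ is $\mathbb Q$-factorial. For a free curve $f$, let $P_f\subset f^*T_{\mathcal V}$ be the maximal ample subbundle. Let $r$ be the largest rank of such a subbundle, and suppose that $r<\dim V$.

Glue two free curves $f,g$ at a non-stacky point $x$, and choose general points $p$ on $f$ and $q$ on $g$. On the nodal curve, $H^1(T_{\mathcal V}(-p))=0$. The evaluation of $H^0(T_{\mathcal V}(-p))$ at $q$ has rank $\dim(P_f(x)+P_g(x))$. So the curve smooths to a free curve whose ample part has at least that rank.

By maximality, the spaces $P_f(x)$ of rank $r$ form a subbundle $\mathcal F$ of the tangent bundle on a dense open set. Every free curve is tangent to $\mathcal F$ there. The curves of rank $r$ through a fixed general point sweep out an $r$-dimensional subvariety tangent to $\mathcal F$.

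Thus $\mathcal F$ is algebraically integrable, and has a nonconstant rational first integral. This function is constant on a general deformation of any free curve. So its polar divisor $G\neq0$ has degree zero on every free curve.

For small $\varepsilon>0$, choose $A\ge0$ with $(V,\Delta+A)$ klt and $K_V+\Delta+A\sim_{\mathbb Q}-\varepsilon G$. By (F5), there is a birational contraction to a Mori fibre space $V'$ on which $G'$ is relatively ample. Then $-(K_{V'}+\Delta')\sim_{\mathbb Q}A'+\varepsilon G'$ is relatively ample too.

By (F6), the orbifold of a general fibre contains a free curve. It is also free in the orbifold of $V'$. A general deformation lies where $V'\dashrightarrow V$ is an isomorphism. This gives a free curve in $\mathcal V$ of positive $G$-degree, a contradiction. ∎

The next deformation is in the style of [KM] and [CZ3].

**Lemma 5.2.** *Let $\mathcal Z$ be a smooth divisor in a smooth separated complex Deligne–Mumford stack $\mathcal V$. Let $f:\mathbb P^1\to\mathcal Z$ have $f^*T_{\mathcal Z}$ ample and $c=\deg f^*\mathcal O(\mathcal Z)>0$. Then there is a map $\tau:\mathbb P^1\to\mathcal V$ with $\tau^*\mathcal Z=c[\infty]$ and $\tau^*T_{\mathcal V}(-\log\mathcal Z)$ ample.*

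*Proof.* Consider
$$0\to\mathcal O\to f^*T_{\mathcal V}(-\log\mathcal Z)\to f^*T_{\mathcal Z}\to0 .$$
Its pullback along $df$ is the Atiyah sequence of $\mathcal O(c)$, so it does not split. The middle term is nef, and a trivial quotient of it would split the sequence. Hence it is ample.

The divisor $\mathcal Z$ defines a smooth map $\mathcal V\to\mathcal A$. The section $t\cdot1$ of $\mathcal O(c[\infty])$ defines $\mathbb P^1\times\mathbb A^1_t\to\mathcal A$, and $f$ lifts this map over $t=0$. The obstruction space $H^1(f^*T_{\mathcal V}(-\log\mathcal Z))$ vanishes. So the lift deforms to $t\ne0$, and ampleness is an open condition. ∎

From now on, ground fields $k$ are finitely generated over $\mathbb C$. We write $\Omega$ for an algebraically closed extension of $k$ of countably infinite transcendence degree. Both $\bar k$ and $\Omega$ are abstractly isomorphic to $\mathbb C$, so the algebraic statements proved above apply over them.

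**Lemma 5.3.** *Let $(V,\Delta)$ be a projective plt pair over $k$ of positive dimension, with standard boundary and $-(K_V+\Delta)$ ample. Suppose that $\lfloor\Delta\rfloor$ is zero or a geometrically integral ample divisor. Put $Z=V$ in the first case and $Z=\lfloor\Delta\rfloor$ in the second. Then $Z$ is rationally connected, and there is a map $\tau:\mathbb P^1_\Omega\to V$ such that:*

* *(a) $(\tau(0),\tau(1))$ lies over the generic point of $V\times V$;*
* *(b) $\tau(\infty)$ lies over the generic point of $Z$;*
* *(c) each point of $\mathbb A^1_\Omega$ maps to the generic point of $V$, or to that of a prime divisor $G$ with $m_G<\infty$; in the second case $m_G$ divides the order of contact.*

*Proof.* We may work over $\bar k$. If $Z=V$, start from the curve of Proposition 5.1.

If $Z$ is a divisor and $\dim V=1$, then $(V,\Delta)\cong(\mathbb P^1,[\infty]+(1-1/m)[0])$. Take $\tau=(aw+b)^m$ with $a,b$ algebraically independent.

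Suppose that $Z$ is a divisor and $\dim V\ge2$. Transversally to a general point of a prime divisor of $Z$, the pair is
$$\big(\mathbb C^2,\ \{x=0\}+(1-1/m)\{y=0\}\big)/\mu_n,$$
where $\mu_n$ acts freely away from the origin. The different has coefficient $1-1/(mn)$ there; see [Ko3, §3.3] and [X, §4].

Take the canonical smooth stack of these quotient singularities, followed by the $m_G$-th roots along all $G\neq Z$. This gives a smooth stack $\mathcal V$ over an open set containing all codimension one points of $V$ and of $Z$. The preimage $\mathcal Z$ of $Z$ is a smooth divisor. Outside codimension two, it is the orbifold of the klt log Fano pair $(Z,\operatorname{Diff}_Z(\Delta-Z))$. Apply Proposition 5.1 to that pair, and then Lemma 5.2.

In both cases that use Proposition 5.1, its curve shows that $Z$ is rationally connected. Let $H$ be a smooth connected chart of the deformation space of the curve obtained, keeping the contact at $\infty$ fixed. Let $\tau$ be a geometric generic point of $H$.

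As in Lemma 3.1, evaluation at $0,1$ and logarithmic evaluation at $\infty$ are smooth. This gives (a) and (b). The evaluation $H\times\mathbb A^1\to\mathcal V$ is also smooth, so the preimage of a closed set of codimension two does not dominate $H$. Together with the root structure, this gives (c). ∎

## 6. Rationally connected families of endpoints

**Definition.** A smooth $k$-variety $U$ has **property (R)** if the following holds. For every morphism $h:U\to Y$ to a projective $k$-scheme, there is a generic curve $\gamma$ such that $(h\gamma)(\infty)$ lies over the generic point of a rationally connected closed subvariety of $Y$.

Property (R) implies $\mathbb A^1$-connectedness, and a point has (R).

All intermediate fields $k\subset L\subset k(U)$ below are algebraically closed in $k(U)$. Put
$$U_L=\{u\in U:L\subset\mathcal O_{U,u}\}.$$
Let $V$ be a projective model of $L$, and $U^\phi$ the domain of $\phi:U\dashrightarrow V$. Then $U_L$ is the generic fibre of $U^\phi\to V$, so it is a smooth $L$-variety. For $L'\subset L$ we have $(U_{L'})_L=U_L$.

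Let $k\subset L'\subsetneq L$, and let $V$ be a normal projective $L'$-variety with function field $L$. Call a pair $(V,\Delta)$ with standard boundary **admissible** if the following holds. For every prime divisor $G$ of $V$ with $m_G<\infty$, including those with $m_G=1$, some prime divisor $E$ of $U$ satisfies
$$\operatorname{ord}_E|_L=m_G\operatorname{ord}_G .$$
Such an $E$ is also a divisor of $U_{L'}$. Admissibility is preserved by birational contractions and by passing to generic fibres. It is also preserved by log resolutions, if exceptional divisors receive coefficient one.

**Proposition 6.1.** *Suppose that $U_L$ has (R), and that some admissible pair $(V,\Delta)$ over $L'$ satisfies the hypotheses of Lemma 5.3. Then $U_{L'}$ has (R).*

*Proof.* We may assume $L'=k$. Take $Z$ and $\tau$ from Lemma 5.3. The pullback $\tau^*U^\phi\to\mathbb A^1_\Omega$ has generic fibre $U_L\otimes_L\Omega(w)$.

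*Local sections.* At a point mapping to the generic point of $V$, this pullback is smooth with nonempty fibre. At a point mapping to the generic point of $G$, use the divisor $E$ given by admissibility. In formal coordinates at a generic point of $E$, the map $\phi$ is
$$(y_1,\dots,y_n)\mapsto(y_1^{m_G},y_2,\dots,y_d).$$
By (c), $\tau$ lifts formally. So there are formal sections everywhere.

By (a), we can choose points $a_0,a_1$ in the fibres over $0,1$ with $(a_0,a_1)$ generic in $U\times_kU$. By (F3), there is a smooth surjective model $\mathcal U\to\mathbb A^1_\Omega$ mapping to $\tau^*U^\phi$, whose fibres over $0,1$ map to $a_0,a_1$.

*The endpoint.* Let $h:U\to Y$ be given. Choose an snc compactification of $U_L$ on which $U_L\to Y_L$ extends. By (R), Lemma 3.1 and Chevalley's theorem, there is a rationally connected $R\subset Y_L$ with the following property. Every geometric point of some dense open set $R^\circ$ is $(h\gamma)(\infty)$ for a very free curve $\gamma$ of $U_L$.

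Let $\mathcal R\subset Y\times V$ be the closure of $R$. Its fibre over the generic point of $Z$ contains a rationally connected subvariety. This is clear if $Z=V$, and is (F2) otherwise. The closure $R'$ of that subvariety is rationally connected over $k$ by (F1). By (b), choose $\xi\in R'(\Omega)$ over the generic point of $R'$ and above $\tau(\infty)$.

The scheme $\mathcal R$ is flat over $\mathcal O_{V,Z}$. Its pullback by $\tau$ to $\Omega[[1/w]]$ is therefore flat, with integral generic fibre. So $\xi$ is the specialization of a point of $R^\circ$ over a finite extension of $\Omega((1/w))$. That point is $(h\gamma)(\infty)$ for a very free curve over $\overline{\Omega((1/w))}$.

Corollary 4.3, applied to $\mathcal U$, now gives $s:\mathbb A^1_\Omega\to U$ with $s(0)=a_0$ and $s(1)=a_1$, such that $(hs)(\infty)$ is the image of $\xi$. Thus $s$ is generic. Its endpoint lies over the generic point of the image of $R'$ in $Y$, which is rationally connected. ∎

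It remains to find admissible pairs. The first lemma uses Campana's orbifold base [Ca].

**Lemma 6.2.** *Suppose that an snc compactification $(X,D)$ of $U$ over $k$ satisfies condition (3) of Theorem B. For every $L\ne k$, there is an admissible snc pair $(V,\Delta)$ over $k$ with $K_V+\Delta$ not pseudoeffective.*

*Proof.* Take a smooth projective model $V$ of $L$. Only finitely many prime divisors of $X$ map into codimension at least two. Their valuations restrict to multiples of divisorial valuations of $L$. After blowing up $V$, we may therefore assume that each prime divisor of $X$ dominates $V$ or a divisor of $V$.

Let $m_G$ be the least multiplicity in $\phi^*G$ of a prime divisor of $U$ dominating $G$, or $\infty$ if there is none. Almost all $m_G$ equal $1$, and the resulting pair is admissible. Pass to a log resolution. The new divisors have $m_G=\infty$, so $\Delta$ becomes snc.

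Let $d=\dim V$, and let $\mathcal L\subset\Omega_X^d(\log D)$ be the saturated invertible subsheaf generically equal to $\phi^*\omega_V$. Suppose that a prime divisor $E$ of $X$ dominates $G$ with multiplicity $m$. A local generator of $\omega_V$, viewed as a section of $\mathcal L$, vanishes along $E$ to order at least $m$ if $E\subset D$. Otherwise it vanishes to order at least $m-1$, and $m\ge m_G$.

In both cases the order is at least $m(1-1/m_G)$. Hence
$$\mathcal L-\phi^*(K_V+\Delta)\ \text{ is }\mathbb Q\text{-effective}.\tag{$**$}$$
Here $\phi^*$ means pullback to a resolution of $\phi$ followed by pushforward to $X$, which preserves pseudoeffectivity. By (3), $K_V+\Delta$ is not pseudoeffective. ∎

**Lemma 6.3.** *If the conclusion of Lemma 6.2 holds for $L$, then some admissible pair over a field $L'\subsetneq L$ satisfies the hypotheses of Lemma 5.3.*

*Proof.* Among admissible snc pairs over all $L'$ with $K+\Delta$ not pseudoeffective, choose one of least dimension. Run the MMP (F5). A log resolution of the generic fibre of the resulting Mori fibre space is again such a pair. By minimality, the base is $\operatorname{Spec}L'$.

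We obtain an admissible $\mathbb Q$-factorial dlt log Fano pair $(V,\Delta)$ of Picard number one. We claim that $\lfloor\Delta\rfloor$ has at most one component. If $\dim V=1$, this follows from $\deg\Delta<2$.

Suppose that $\dim V\ge2$ and that $D_1,D_2$ are distinct components. Choose a rational function $\psi$ with divisor $aD_1-bD_2$, where $a,b>0$. The set $D_1\cap D_2$ has pure codimension two, and the pair is snc at its generic points [Ko3, Theorem 4.16]. Choose a log resolution $\mu:\tilde V\to V$ that resolves $\psi$ and is toroidal over those points. Then
$$K_{\tilde V}+\tilde\Delta=\mu^*(K_V+\Delta)+\Theta,$$
where $\Theta$ is exceptional and $\mu(\Theta)$ contains no component of $D_1\cap D_2$.

Let $F$ be a component of a general geometric fibre of $\psi\mu$. Each component of $\mu(\Theta)$ either has codimension at least three, or is not contained in the base locus $D_1\cap D_2$. So $\mu(F)\cap\mu(\Theta)$ has codimension at least two in $\mu(F)$. For $H$ ample on $V$, it follows that
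$$(K_F+\tilde\Delta|_F)\cdot(\mu^*H)^{\dim F-1}=(K_V+\Delta)\cdot H^{\dim F-1}\cdot\mu(F)<0 .$$
The generic fibre of the Stein factorization of $\psi\mu$ thus contradicts minimality. This proves the claim.

So the pair is plt. If $\lfloor\Delta\rfloor\ne0$, it is normal and ample. It is geometrically connected, by ampleness if $\dim V\geq2$ and by its degree if $\dim V=1$. Hence it is geometrically integral. ∎

**Theorem 6.4.** *If $(X,D)$ over $k$ satisfies condition (3) of Theorem B, then $U=X\setminus D$ has (R).*

*Proof.* Choose $L$ of least transcendence degree over $k$ such that $U_L$ has (R). Such a field exists, since $L=k(U)$ qualifies. If $L\ne k$, then Lemmas 6.2 and 6.3 and Proposition 6.1 give a smaller one. So $L=k$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B.** A very free $\mathbb A^1$-curve gives (1)$\Rightarrow$(2).

Assume (2). Then $H^1(f^*T^{\log}(-x))=0$ for all $x\in C$. So the deformations of $f$ with all $f^*D_i$ fixed cover a dense open subset of $X$. A pseudoeffective line bundle has nonnegative degree on these curves. An invertible subsheaf of $\Omega_X^p(\log D)$ has negative degree on a general one, because the pullback of $T^{\log}$ is ample. This proves (3). Theorem 6.4 gives (3)$\Rightarrow$(1).

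Restriction to very free curves gives (1)$\Rightarrow$(4). Conversely, assume (4) and nonvanishing, which holds in dimension at most three by the log MMP and log abundance [KMM]. The proof of Theorem 6.4 used (3) only in the last line of Lemma 6.2. If $K_V+\Delta$ were pseudoeffective there, nonvanishing and $(**)$ would give a nonzero section of some $\mathcal L^{\otimes m}\subset\Omega^1_X(\log D)^{\otimes dm}$. This contradicts (4). So $U$ has (R), and (1) holds. ∎

**Proof of Theorem A.** Since $U(K)\ne\emptyset$ by (F1), it suffices to treat $S=\{v\}$. By (F3), we must find a section of a smooth surjective model over $B\setminus\{v\}$. By Lemmas 3.3 and 4.2, we may assume that $U$ is simply connected.

Let $(X,D)$ be an snc compactification over $K$. It satisfies condition (3), by Theorem B over $\bar K$. Apply Theorem 6.4 with $k=K$ and with $h$ the inclusion $U\subset X$. By Lemma 3.1 and Chevalley's theorem, we obtain a rationally connected $K$-subvariety of $X$ whose general geometric points are endpoints of very free curves.

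By (F1), one of these endpoints is $K$-rational. Lemma 3.2 gives a very free curve over $K_v$, and Theorem 4.1 gives the section. ∎

**Proof of Theorem C, without (F5) or (F6).** Apply Lemma 5.2 to a very free rational curve in $D_{\bar K}$. It shows that $U=X\setminus D$ is $\mathbb A^1$-connected. By Lemma 3.1, the endpoints of very free curves fill a dense open subset of $D$.

Let $U'\to U$ be the cover of Lemma 4.2, and let $X'$ be the normalization of $X$ in $U'$. By Abhyankar's lemma, $X'$ is smooth and its boundary $D'$ is étale over $D$. Being ample, $D'$ is geometrically connected. Since smooth projective rationally connected varieties are simply connected, $D'\cong D$.

Thus $(X',D')$ satisfies the same hypotheses, and we may assume that $U$ is simply connected. By (F1), some endpoint lies in $D(K)$. Lemma 3.2 and Theorem 4.1 finish the proof. ∎
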